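# $p$-adic $L$-functions for $\mathrm{GL}(n)$ at non-ordinary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a totally imaginary field with a CM type $\Phi$, let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_n$ over $F$, and let $p$ be any prime. We interpolate the critical values of $L(s,\Pi\otimes\chi)$ in the range attached to $\Phi$. No self-duality or ordinarity is assumed. If $\Pi$ is sufficiently ramified at $p$, the whole infinity type of $\chi$ varies. For $n=1$ this gives, under the ramification hypothesis, the families left open by Kings and Sprang. With no hypothesis at $p$, we interpolate the twists whose infinity type is supported on $\Phi$.

## 1. Introduction

This paper constructs $p$-adic $L$-functions of Katz type in every rank, at primes where the CM type need not be ordinary. Part I expresses critical values as moments of one cohomology class on a CM abelian variety. Part II shows that these moments vary analytically.

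### 1.1. About the problem

The infinity type of a critical Hecke character of $F$ has two parts, one on a CM type $\Phi$ and one on its conjugate $\bar\Phi$. The type $\Phi$ is *ordinary* at $p$ if $\Phi$ and $\bar\Phi$ induce disjoint sets of $p$-adic places. In that case a single measure interpolates the critical values as both parts vary [Ka, KS1].

At a non-ordinary unramified prime, Kings and Sprang [KS2] interpolate the characters whose $\bar\Phi$-part is zero. They note that families in which both parts vary seem out of reach of their method. Such families are needed to vary the infinity type while staying at the center of the functional equation.

We construct them for every $F$ containing a CM field, every $p$ and every $n$. The interpolation formula is
$$
\mathcal L_p(\hat\chi)=\frac{1}{\Omega_p(k,y)}\cdot\frac{\Gamma_{\lambda+k}(0)\,L^{(p)}\!\left(\tfrac{1-n}2,\Pi\otimes\chi\right)}{\Omega(\lambda+k)} .
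$$
Here $\lambda$ is the weight of $\Pi$ and $k$ is the infinity type of $\chi$. The factors $\Omega$ and $\Omega_p$ are explicit monomials in complex and $p$-adic CM periods, and $y$ records the ramification of $\Pi_p$.

The function $\mathcal L_p$ is rigid analytic on an affinoid open subgroup of the full character variety. This subgroup grows with the ramification of $\Pi_p$. The ramification hypothesis holds for every $\Pi$ after a sufficiently ramified twist. It also holds if $\Pi$ is supercuspidal of large depth above $p$. The precise statement is Main Theorem 5.1.1.

The construction has two steps. First, we pull back an Eisenstein class for $\mathrm{GL}(n^2)$ to $\mathrm{GL}(n)\times\mathrm{GL}(n)$. This turns the Godement–Jacquet integral into a cup product, and the critical values become Taylor coefficients at a torsion point of the Poincaré bundle.

Second, on a polydisc of *fixed* radius around any torsion point, a section of that bundle is a convergent series times an explicit exponential. The exponential dominates when the point has large $p$-power order. Each determinantal differential operator is then close to a scalar, and can be raised to a $p$-adic power.

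#### 1.1.1. What is not proved

We obtain no family with both parts varying when $\Pi_p$ has small conductor, and we do not optimize the ramification bound. Algebraicity is proved over $\overline{\mathbb Q}$, without Galois equivariance. Values outside the range of interpolation are not studied.

### 1.2. History

For imaginary quadratic $F$ and inert $p$, Schneider and Teitelbaum [ST] constructed a one-variable function, following work of Katz and Boxall.

The closest predecessor of our main result is due to Andreatta and Iovita [AI]. For imaginary quadratic $F$ and odd non-split $p$, they treat Hecke characters, and central values for elliptic cusp forms, with both parts varying. They also require a large conductor at $p$. Kriz [Kr] has another approach in that setting. Both arguments take place on modular curves.

In higher rank, [EHLS] treats ordinary forms on unitary groups at split primes. D. Liu [Li] treats $\mathrm{GL}(n)\times\mathrm{GL}(n)$ for arbitrary CM types, assuming ordinary refinements. His balanced range contains finitely many infinity types.

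Several ingredients below come from earlier work.

- The class of Section 2 is a variant of the equivariant class of Kings and Sprang [KS1]. Expanding sections of the Poincaré bundle at torsion points goes back to Bannai and Kobayashi [BK].
- Our differential form is a transgression like those of Bergeron, Charollois and García [BCG].
- Characters given by Cartier duality are the basis of [ST, KS2].
- In Section 3.3(B) we take a Fourier transform at $p$ and apply the Godement–Jacquet functional equation, as in [EHLS, §4.3].

### 1.3. Contents and structure

Section 2 constructs the Eisenstein class, and Section 3 computes its pairing with cusp forms. Section 4 contains the $p$-adic estimate. The main theorem is stated and proved in Section 5.

### 1.4. Notation and conventions

#### 1.4.1. Fields

Fix an isomorphism $\mathbb C\cong\mathbb C_p$. Let $F$ have degree $2d$, ring of integers $\mathcal O$ and different $\mathfrak d$. Let $\Phi\subset\mathrm{Hom}(F,\mathbb C)$ be induced from a CM type of a CM subfield.

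Put $F_p=F\otimes\mathbb Q_p$, $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$ and $\mathfrak M=M_n(\mathcal O_p)$. Every embedding of $F$ extends to a map $F_p\to\mathbb C_p$. Write $e(t)=\exp(2\pi it)$. For $a\in F_p$ put $\psi(a)=e(\{\mathrm{Tr}\,a\}_p)$, where $\{\ \}_p$ is the $p$-adic fractional part. Finally, $G=\mathrm{GL}_n$, and $\mathbb A_f$ is the ring of finite adèles of $F$.

#### 1.4.2. Weights

A weight $\lambda$ assigns integers $\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n}$, with sum $|\lambda_\tau|$, to each embedding $\tau$. Let $\rho=\bigotimes_\tau\rho_\tau$ be the corresponding representation of $G(F)$, on the space $W_\lambda$. A cuspidal representation $\Pi$ has weight $\lambda$ if $\Pi_\infty\otimes W_\lambda^\vee$ has nonzero relative Lie algebra cohomology.

We call $\lambda$ *$\Phi$-critical* if
$$\lambda_{\sigma,n}\ge n\quad(\sigma\in\Phi),\qquad \lambda_{\tau,1}\le0\quad(\tau\in\bar\Phi).$$
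Put
$$s_0=\frac{1-n}2,\qquad \Gamma_\lambda(s)=\prod_{\sigma\in\Phi}\prod_{i=1}^n\Gamma(s+\lambda_{\sigma,i}+1-i).$$
For $\Phi$-critical $\lambda$, the point $s_0$ is critical, and $\Gamma_\lambda(s)$ equals $L(s+s_0,\Pi_\infty)$ up to an exponential factor. The other critical points are reached by twisting with the norm.

#### 1.4.3. Characters

A Hecke character $\chi$ has type $k=(k_\tau)$ if $\chi_\infty(z)=\prod\tau(z)^{k_\tau}$. Then $\Pi\otimes\chi$ has weight $\lambda+k$. If $\chi$ is unramified outside $p$, then
$$\hat\chi(a)=\chi_f(a)\prod_\tau\tau(a_p)^{k_\tau}$$
is a $p$-adic character of the ray class group $\mathrm{Cl}_F(p^\infty)$.

For $m\ge2$, let $\mathcal W_m$ be the affinoid of characters of $\mathrm{Cl}_F(p^\infty)$ whose restriction to $1+p^m\mathcal O_p$ has the form
$$u\mapsto\prod_\tau\exp(\kappa_\tau\log\tau(u)),\qquad|\kappa_\tau|_p\le p^{m-2}.$$
The $\kappa_\tau$ are analytic functions on $\mathcal W_m$, and the $\mathcal W_m$ exhaust the character variety. If $\chi$ has type $k$ and conductor dividing $p^m$, then $\hat\chi\in\mathcal W_m$ and $\kappa=k$. Let $\mathcal W_m^\Phi\subset\mathcal W_m$ be the locus where $\kappa_\tau=0$ for all $\tau\in\bar\Phi$.

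#### 1.4.4. Periods

The torus $B=\mathbb C^\Phi/\mathcal O$ is an abelian variety defined over $\overline{\mathbb Q}$, with good reduction over $\mathcal O_{\mathbb C_p}$. Choose $\Omega_\sigma\in\mathbb C^\times$ so that $\Omega_\sigma dz_\sigma$ is defined over $\overline{\mathbb Q}$.

By Cartier duality, the character $\psi$ of $B[p^\infty](\mathbb C)=F_p/\mathcal O_p$ comes from a homomorphism $\varepsilon:B[p^\infty]\to\mu_{p^\infty}$ over $\mathcal O_{\mathbb C_p}$. Write
$$\varepsilon^*(dT/T)=\sum_{\sigma\in\Phi}c_\sigma\,dz_\sigma,\qquad c_\sigma=\Omega_{p,\sigma}\Omega_\sigma .$$
The Hodge–Tate map is surjective [Ta, §4], and $\varepsilon$ generates the rational Tate module of the Cartier dual over $F_p$. Hence every $c_\sigma$ is nonzero. Using $\bar\Phi$ in place of $\Phi$ defines $\Omega_\tau$, $\Omega_{p,\tau}$ and $c_\tau$ for $\tau\in\bar\Phi$.

For $y\in G(F_p)$, put
$$\Omega(\lambda)=(2\pi i)^{-dn(n-1)/2}\prod_{\sigma\in\Phi}\Omega_\sigma^{|\lambda_\sigma|}\prod_{\tau\in\bar\Phi}\Big(\frac{2\pi i}{\Omega_\tau}\Big)^{|\lambda_\tau|},$$
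$$\Omega_p(k,y)=\prod_{\sigma\in\Phi}\big(\Omega_{p,\sigma}^n\,\sigma(\det y)\big)^{k_\sigma}\prod_{\tau\in\bar\Phi}\Omega_{p,\tau}^{-nk_\tau}.$$

# Part I: Critical values as moments

## 2. The Eisenstein class

*Plan of this section.* We define the class by its residue. We then prove that its moments are algebraic, and represent them by differential forms.

### 2.1. Elementary functions

Let $M=M_n(F)$. Write $M\otimes_{\mathbb Q}\mathbb C=V\oplus V'$, where $V=M_n(\mathbb C)^\Phi$ and $V'=M_n(\mathbb C)^{\bar\Phi}$. Denote the projections by $v\mapsto v^+$ and $v\mapsto v^-$. Put $N=\dim V=dn^2$ and $\langle a,b\rangle=\sum_\tau\mathrm{tr}(a_\tau b_\tau)$.

For an $\mathcal O$-lattice $\Lambda\subset M$, let $\Lambda'$ be its $\mathbb Z$-dual under this pairing. An *elementary function* on $M$ is a root of unity times
$$v\mapsto e(\langle v,y\rangle)\,\mathbf 1_{x+\Lambda}(v),\qquad x\in M\setminus\Lambda,\quad y\in M\setminus\Lambda'.$$

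Fix an elementary function $\varphi$. Let $\Delta=\Delta_1\times\Delta_2$ be a product of torsion-free arithmetic subgroups of $G(F)$ with $\varphi(\gamma_1v\gamma_2^{-1})=\varphi(v)$ for all $(\gamma_1,\gamma_2)\in\Delta$.

We use variables $z,\xi\in V$ and $w,\zeta\in V'$. The group $\Delta$ acts on $z,\zeta,x,\Lambda$ by $a\mapsto\gamma_1a\gamma_2^{-1}$. It acts on $w,\xi,y,\Lambda'$ by $a\mapsto\gamma_2a\gamma_1^{-1}$. It preserves $x+\Lambda$ and $y+\Lambda'$.

### 2.2. Definition of the class

Let $A=V/\Lambda^+$ and $A'=V'/\Lambda'^-$. Let $\mathcal P$ be the line bundle on $A\times A'$ whose local sections are the holomorphic functions satisfying
$$
\begin{aligned}
f(z+l^+,w)&=e(-\langle l,y\rangle-\langle l^-,w\rangle)f(z,w) &&(l\in\Lambda),\\
f(z,w+l'^-)&=e(\langle x,l'\rangle+\langle z,l'^+\rangle)f(z,w)&&(l'\in\Lambda').
\end{aligned}\tag{1}
$$
The two rules are compatible because $\langle l,l'\rangle\in\mathbb Z$. The bundle is algebraic by GAGA, and $\Delta$ acts on it by substitution.

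We have $\mathcal P=\mathcal P_0\otimes\mathcal T$. Here $\mathcal P_0$, the case $x=y=0$, is the Poincaré bundle. The factor $\mathcal T$ is the flat bundle attached to the finite order character $e(\langle x,l'\rangle-\langle l,y\rangle)$.

Put $U'=A'\setminus\{-y^-\}$, $Z=\{-x^+\}\times U'$ and $U=(A\times U')\setminus Z$. The origin lies in $U$. Let $\omega=\mathbb C\,dz=\bigwedge^NV^*$.

By (1), the rule
$$(-v^+,w)\mapsto\varphi(v)\,e(\langle v^-,w\rangle),\qquad v\in x+\Lambda,$$
defines a $\Delta$-invariant section $\vartheta$ of $\mathcal P$ on $\{-x^+\}\times A'$. Multiply it by the fundamental class $[dz/(z_1\cdots z_N)]$, where the $z_i$ are linear coordinates centered at $-x^+$. This gives an invariant class $\delta\in H^N_Z(A\times U',\mathcal P\otimes\omega)$.

**Proposition 2.2.1.** *There is a unique equivariant cohomology class $E\in H^{N-1}(U,\Delta;\mathcal P\otimes\omega)$ with residue $\delta$.*

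*Proof.* The restriction of $\mathcal P$ to $A\times\{w\}$ is isomorphic to the flat bundle with character $l\mapsto e(-\langle l^-,y^-+w\rangle)$. This is trivial only if $y^-+w\in\Lambda'^-$. A nontrivial bundle in $\mathrm{Pic}^0$ has no cohomology [Mu, §8]. So $R\Gamma(A\times U',\mathcal P)=0$ by base change.

Thus $H^i(U,\mathcal P)\cong H^{i+1}_Z(A\times U',\mathcal P)$, which vanishes for $i<N-1$. The equivariant spectral sequence now identifies $H^{N-1}(U,\Delta;\mathcal P\otimes\omega)$ with the $\Delta$-invariants of $H^N_Z(A\times U',\mathcal P\otimes\omega)$. ∎

### 2.3. Moments and their algebraicity

The description (1) identifies the completed stalk of $\mathcal P$ at the origin with $\mathbb C[[z,w]]$. A series $f$ defines a functional on polynomials $P(\xi,\zeta)$ by
$$\mu_f(P)=\big(P(-\partial_z,\partial_w/2\pi i)f\big)(0).$$
The normalization is such that $f=\exp(-\langle\xi,z\rangle)\,e(\langle\zeta,w\rangle)$ gives evaluation at $(\xi,\zeta)$.

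Define a rational function with values in $\mathrm{End}(W_\lambda)$ by
$$Q_\lambda(\xi,\zeta)=\bigotimes_{\sigma\in\Phi}\rho_\sigma(\xi_\sigma)\det(\xi_\sigma)^{-n}\otimes\bigotimes_{\tau\in\bar\Phi}\rho_\tau(\zeta_\tau)^{-1}.$$
Suppose that $\lambda$ is $\Phi$-critical, so that $Q_\lambda$ is a polynomial. Let $\Delta$ act on $\mathrm{End}(W_\lambda)$ by $T\mapsto\rho(\gamma_2)T\rho(\gamma_1)^{-1}$. The map $f\,dz\mapsto\mu_f(Q_\lambda)$ is equivariant, because the factors $\det(\xi_\sigma)^{-n}$ cancel the character of $\omega$. It depends only on a finite jet of $f$. Applying it to $E$ gives
$$E_\lambda(\varphi)\in H^{N-1}(\Delta,\mathrm{End}(W_\lambda)).$$

The bundle $\mathcal P_0$ is symmetric, so it is defined over $\overline{\mathbb Q}$. Choose a rational section $f_0$ of it, with $f_0(0,0)=1$ and with divisor defined over $\overline{\mathbb Q}$.

**Lemma 2.3.1.** *The Taylor series of $f_0$ has algebraic coefficients in the coordinates $\Omega_\sigma z_\sigma$ and $\Omega_\tau w_\tau$. It converges $p$-adically near the origin.*

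*Proof.* Choose $b\in\mathcal O$ whose $2d$ conjugates are multiplicatively independent. For example, take a generator of a power of a prime ideal above a completely split rational prime.

By (1), the functions $f_0(bz,w)$ and $f_0(z,bw)$ obey the same transformation rules. Their ratio $R$ is therefore a rational function on $A\times A'$. Its divisor is defined over $\overline{\mathbb Q}$ and $R(0,0)=1$, so $R$ is defined over $\overline{\mathbb Q}$. Hence $\log R$ has algebraic coefficients in the stated coordinates, and converges $p$-adically near the origin.

Consider a monomial of degree $j_\sigma$ in $z_\sigma$ and $j_\tau$ in $w_\tau$, with total degree $j>0$. Its coefficient in $\log R$ is its coefficient in $\log f_0$ times
$$\prod_{\sigma\in\Phi}\sigma(b)^{j_\sigma}-\prod_{\tau\in\bar\Phi}\tau(b)^{j_\tau}.$$
This is a nonzero integer in a fixed number field, and its complex absolute values are at most $C^j$. By the product formula, its $p$-adic absolute value is at least $C'^{-j}$. Both assertions follow for $\log f_0$, and hence for $f_0$. ∎

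**Corollary 2.3.2.** *The class $(2\pi i)^{-dn(n-1)/2}\,\Omega(\lambda)^{-1}E_\lambda(\varphi)$ is defined over $\overline{\mathbb Q}$.*

*Proof.* Give $\mathcal P$ the unique $\overline{\mathbb Q}$-structure for which evaluation at the origin is rational. By uniqueness, $\Delta$ preserves it. Sections of $\mathcal T$ are functions on a finite cover of $A\times A'$. So, by the lemma, rational sections of $\mathcal P$ defined over $\overline{\mathbb Q}$ have algebraic Taylor coefficients in the stated coordinates.

Along $A\times\{0\}$, sections of $\mathcal P$ are again functions on a finite cover. The value of $\vartheta$ at $(-x^+,0)$ is a root of unity. Since $\vartheta$ is a global section of a trivial bundle, it is defined over $\overline{\mathbb Q}$. So are $\delta$ and $E$.

Finally, $\prod_\sigma\Omega_\sigma^{n^2}dz$ is algebraic. The polynomial $Q_\lambda$ has degree $|\lambda_\sigma|-n^2$ in $\xi_\sigma$ and degree $-|\lambda_\tau|$ in $\zeta_\tau$. Collecting the powers of the periods gives the result. ∎

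### 2.4. A representing differential form

Let $\tilde X$ be the product over $\Phi$ of the cones of positive hermitian $n\times n$ matrices, with the action $h\mapsto\gamma h\gamma^*$. Let $X\cong\tilde X/\mathbb R_{>0}$ be the locus $\prod_\sigma\det h_\sigma=1$. For $h=(h_1,h_2)\in\tilde X^2$, put
$$\xi(h,z)=h_2z^*h_1^{-1}\in V,\qquad \eta(h,z)=e^{-\langle\xi,z\rangle}\,d\xi_1\wedge\dots\wedge d\xi_N .$$
The function $\langle\xi,z\rangle$ is a positive hermitian form in $z$. The form $\eta$ involves only $dh$ and $d\bar z$. It is closed under $d_h+\bar\partial_z$, because this operator sends $\langle\xi,z\rangle$ to $\langle d\xi,z\rangle$. The product $\eta\otimes dz$ is invariant.

We write $\int_t$ for the following operation: pull back along $(t,h_1,h_2)\mapsto(t^{-1}h_1,h_2)$, with $h_1,h_2\in X$, and integrate over $t>0$.

**Proposition 2.4.1.** *Up to a sign depending only on $N$, the class $E_\lambda(\varphi)$ is represented on $\Delta\backslash X^2$ by $\int_t\Theta_\varphi$, where*
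$$\Theta_\varphi=\sum_{v\in G(F)}\varphi(v)\,Q_\lambda(\xi(h,v^+),v^-)\,\eta(h,v^+).$$
*The form $\Theta_\varphi$ decreases rapidly as $t\to0$ and as $t\to\infty$, locally uniformly on $X^2$.*

*Proof.* Work modulo a large power of the maximal ideal of $\mathbb C[[w]]$. Then $\mathcal P$ becomes a vector bundle on $A$, an iterated extension of the nontrivial bundle $\mathcal P|_{A\times\{0\}}$. The proof of Proposition 2.2.1 applies to its analytic cohomology. An equivariant class of degree $N-1$ on $A\setminus\{-x^+\}$ is therefore determined by its residue.

The group $\Delta$ acts freely and properly on the contractible space $X^2$. So equivariant cohomology is computed by invariant forms on $X^2\times(A\setminus\{-x^+\})$, with differential $d_h+\bar\partial_z$. Consider
$$\theta=\sum_{v\in x+\Lambda}\varphi(v)\,e(\langle v^-,w\rangle)\,\eta(h,z+v^+).$$
It satisfies the first rule in (1). Away from $z=-x^+$ it decreases rapidly as $t\to\infty$. By Poisson summation it decreases rapidly as $t\to0$, with all derivatives, since $y\notin\Lambda'$. Hence $\int_t\theta\otimes dz$ is closed and invariant.

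Near $z=-v^+$, this form differs by a smooth form from the integral of the term indexed by $v$. We have
$$\int_t\eta=\pm(N-1)!\,\langle\xi,z\rangle^{-N}\sum_i(-1)^{i-1}\xi_i\,d\xi_1\wedge\cdots\widehat{d\xi_i}\cdots\wedge d\xi_N .$$
For fixed $h$ this is the Bochner–Martinelli form. It is the Dolbeault representative of $\pm[1/(z_1\cdots z_N)]$ [GH, Ch. 5, §1]. So $\int_t\theta\otimes dz$ has residue $\pm\delta$, and represents $\pm E$.

To restrict to jets at the origin, set $\bar z$ and $d\bar z$ equal to zero. This replaces $\eta(h,z+v^+)$ by $\exp(-\langle\xi(h,v^+),z\rangle)\,\eta(h,v^+)$. Taking the $Q_\lambda$-moment gives the stated formula with $v$ running over $M$.

If $v$ is singular, the map $h\mapsto\xi(h,v^+)$ lands in a complex manifold of matrices of fixed smaller rank. The holomorphic top form $d\xi$ then pulls back to zero, so only $v\in G(F)$ contributes. ∎

## 3. Zeta integrals

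*Plan of this section.* We pair the Eisenstein class with two cuspidal classes and unfold. We then choose the local data, first away from $p$ and then at $p$.

### 3.1. Cuspidal classes

For a neat compact open subgroup $K\subset G(\mathbb A_f)$, put
$$\tilde Y_K=G(F)\backslash\tilde X\times G(\mathbb A_f)/K,\qquad Y_K=\tilde Y_K/\mathbb R_{>0}=\coprod_g\Delta_g\backslash X .$$
Here $\Delta_g=G(F)\cap gKg^{-1}$. By weak approximation, we take representatives with $g_p=1$. The manifold $Y_K$ is oriented, of dimension $N-1$.

Let $\Pi$ be cuspidal of weight $\lambda$. Cuspidal harmonic forms decrease rapidly, so they define compactly supported classes [Bo, §5]. Such a form pairs nontrivially with its Hodge dual. Thus, for some $q$, there are equivariant embeddings
$$\Pi_f^\vee\hookrightarrow\varinjlim_KH_c^{N-1-q}(Y_K,W_\lambda),\qquad\Pi_f\hookrightarrow\varinjlim_KH^q_c(Y_K,W_\lambda^\vee)$$
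on which the Poincaré pairing $(\alpha,\beta)=\mathrm{vol}(K)\int_{Y_K}\alpha\wedge\beta$ is nonzero. We normalize Haar measure by $\mathrm{vol}\,G(\hat{\mathcal O})=1$.

The representation $\Pi_f$ is defined over $\overline{\mathbb Q}$ [Cl, Thm. 3.13]. So the embeddings can be chosen over $\overline{\mathbb Q}$. We represent classes $\alpha\in\Pi_f^\vee$ and $\beta\in\Pi_f$ by closed forms of compact support.

### 3.2. The global formula

Let $\phi$ be a Schwartz function on $M_n(\mathbb A_f)$ whose restriction to $M$ is elementary. Take $K$ fixing $\alpha$ and $\beta$, and such that $\phi$ is bi-$K$-invariant. Each function $\varphi_{g_1,g_2}(v)=\phi(g_1^{-1}vg_2)$ is then elementary and invariant under $\Delta_{g_1}\times\Delta_{g_2}$. Put
$$Z(s,\phi,\alpha,\beta)=\int_{G(\mathbb A_f)}\phi(u)\,(\alpha,u\beta)\,|\det u|^s\,du .$$

**Proposition 3.2.1.** *Let $\lambda$ be $\Phi$-critical. Then $Z(s,\phi,\alpha,\beta)$ continues to an entire function, and*
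$$\sum_{g_1,g_2}\int E_\lambda(\varphi_{g_1,g_2})\wedge\alpha\wedge\beta=C\,(2\pi i)^{dn(n-1)/2}\,\Gamma_\lambda(0)\,Z(0,\phi,\alpha,\beta).$$
*The integrals are over $\Delta_{g_1}\backslash X\times\Delta_{g_2}\backslash X$, with $\alpha$ on the first factor and $\beta$ on the second. The constant $C\in\mathbb Q^\times$ depends only on $K$ and $q$.*

*Proof.* The function
$$\nu=|\det(g_1^{-1}g_2)|\prod_\sigma\det(h_{2,\sigma}h_{1,\sigma}^{-1})$$
descends to $\tilde Y_K^2$. Let $I(s)$ be the left side with $E_\lambda(\varphi)$ replaced by $\int_t\nu^s\Theta_\varphi$. By Proposition 2.4.1, $I(s)$ is entire, and $I(0)$ is the left side up to sign.

For $\mathrm{Re}\,s$ large, unfold the sum over $v\in G(F)$ against the first copy of $\tilde Y_K$. This gives
$$I(s)=\pm\mathrm{vol}(K)^{-1}\sum_{g}\int_{\Delta_g\backslash(\tilde X\times X)}\mathcal K_s\wedge\alpha_s(h_1,g)\wedge\beta(h_2,g),$$
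where $\Delta_g$ acts diagonally. Here, with $\xi=h_2h_1^{-1}$,
$$\alpha_s=\int\phi(u)|\det u|^s\,u^{-1}\alpha\,du,\qquad\mathcal K_s=\Big(\bigotimes_{\sigma\in\Phi}e^{-\mathrm{tr}\,\xi_\sigma}\rho_\sigma(\xi_\sigma)\det(\xi_\sigma)^{s-n}\Big)d\xi .$$

We check convergence using invariant metrics. The form $\alpha$ and its derivatives are $O\big((|\det g|\prod_\sigma\det h_\sigma)^c\big)$ for a fixed real $c$. So $\alpha_s$ converges for $\mathrm{Re}\,s$ large, is closed, and satisfies a bound of the same form.

The eigenvalues $a$ of the $\xi_\sigma$ are positive, and $|e^{-a}a^s|\ll_s\min(a,a^{-1})^{\mathrm{Re}\,s}$. Hence $\mathcal K_s$ decays exponentially in $\mathrm{dist}(h_1,h_2)$, at a rate tending to infinity with $\mathrm{Re}\,s$. This justifies the unfolding.

The form $\mathcal K_s$ is closed, since it is locally the pullback of a holomorphic form of top degree. The geodesic homotopy from $h_1$ to $h_2$ is equivariant. It gives $\alpha_s(h_1,g)-\alpha_s(h_2,g)=dH$, where $H$ grows at most exponentially, at a rate independent of $s$. By Stokes' theorem, we may replace $\alpha_s(h_1,g)$ by $\alpha_s(h_2,g)$.

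It remains to integrate $\mathcal K_s$ over $h_1$. By equivariance we may take $h_2=1$. The integral at $\sigma$ commutes with $U(n)$, so it is scalar. Its highest weight coefficient is Gindikin's gamma integral [FK, Thm. VII.1.1], which gives
$$\int_{\xi>0}e^{-\mathrm{tr}\,\xi}\rho_\sigma(\xi)\det(\xi)^{s-n}d\xi=\pm(2\pi i)^{n(n-1)/2}\prod_{i=1}^n\Gamma(s+\lambda_{\sigma,i}+1-i).$$
Since $(\alpha_s,\beta)=Z(s,\phi,\alpha,\beta)$, we obtain $I(s)=C(2\pi i)^{dn(n-1)/2}\Gamma_\lambda(s)Z(s,\phi,\alpha,\beta)$ up to a fixed sign. Now continue to $s=0$. ∎

For factorizable data, $Z$ is the product of the local Godement–Jacquet integrals at $s+s_0$. By [GJ, Thm. 3.3], a finite sum of local integrals at $v$ equals $L(s+s_0,\Pi_v)$. At unramified places the spherical data suffice [GJ, Lemma 6.10].

These identities persist under unramified twists, which only shift $s$. They are linear conditions with algebraic coefficients, so the data can be taken over $\overline{\mathbb Q}$. We fix such data at all finite $v\nmid p$.

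### 3.3. Local data at places dividing $p$

**Definition 3.3.1.** Let $r\ge1$ and $y\in G(F_p)$. We say that $\Pi_p$ is *$r$-deep with parameter $y$* if there is an open ideal $\mathfrak a\subset p^r\mathcal O_p$ such that
$$y^{-1}\in p^r\mathfrak a\mathfrak d\,\mathfrak M\qquad\text{and}\qquad\int_{1+\mathfrak a\mathfrak M}\psi(\mathrm{tr}\,y(u-1))\,\Pi_p(u)\,du\neq0 .$$

**Lemma 3.3.2.**

1. *Suppose $\Pi_p$ has a nonzero vector fixed by $1+p^a\mathfrak M$, with $a\geq 1$. Let $\chi_0$ have conductor at $p$ divisible by $p^{r+\max(r,a)}$. Then $(\Pi\otimes\chi_0)_p$ is $r$-deep.*
2. *Suppose $\Pi_v$ is supercuspidal of depth at least $2r\,\mathrm{ord}_v(p)$ for each $v\mid p$. Then $\Pi_p$ is $r$-deep.*

*Proof.* (1) Let $\mathfrak f\subset\mathcal O_p$ be the conductor, and put $\mathfrak a=p^{-r}\mathfrak f$. Since $\mathfrak a^2\subset\mathfrak f$, there is a generator $y$ of $(\mathfrak f\mathfrak d)^{-1}$ such that $\chi_0(\det u)=\psi(-\mathrm{tr}\,y(u-1))$ on $1+\mathfrak a\mathfrak M$. The integral is nonzero on the fixed vector.

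(2) We work at one place, and write $\perp$ for duality under $\psi\circ\mathrm{tr}$. A supercuspidal representation of positive depth contains a simple stratum [BuK, Ch. 8]. So there are:

- a hereditary order $\mathfrak A\subset\mathfrak M$ with radical $\mathfrak P$;
- an integer $j$ with $\mathfrak P^j\subset p^{2r}\mathfrak M$;
- an element $y_0$ with $y_0\mathfrak A=(\mathfrak P^{j+1})^\perp$, such that $1+\mathfrak P^j$ acts on some nonzero vector by $\psi(-\mathrm{tr}\,y_0(u-1))$.

The function $\psi(\mathrm{tr}\,y_0(u-1))\mathbf 1_{1+\mathfrak P^j}(u)$ thus acts nontrivially. It is a linear combination of the functions $\psi(\mathrm{tr}\,y(u-1))\mathbf 1_{1+p^r\mathfrak M}(u)$, with $y\in y_0+(\mathfrak P^j)^\perp=y_0(1+\mathfrak P)$. One of these acts nontrivially. For that $y$ we have $y\mathfrak A=(\mathfrak P^{j+1})^\perp\supset p^{-2r}\mathfrak d^{-1}\mathfrak M$. Hence $y^{-1}\in p^{2r}\mathfrak d\,\mathfrak M$, and we take $\mathfrak a=(p^r)$. ∎

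We use two choices of data at $p$. In both, $\chi$ has conductor dividing $p^m$, and $r\ge m$.

**(A)** Let $\Pi_p$ be $r$-deep. Put $x_p=1$, $y_p=y$ and $\Lambda_p=\mathfrak a\mathfrak M$.

**(B)** Let $\Pi_p$ have a nonzero vector fixed by $1+p^r\mathfrak M$. Put $x_p=0$, $y_p=1$ and $\Lambda_p=p^{-r}\mathfrak d^{-1}\mathfrak M$.

In each case set
$$\phi_p(u)=\psi(\mathrm{tr}\,y_p(u-x_p))\,\mathbf 1_{x_p+\Lambda_p}(u).$$
By construction,
$$y_p^{-1}\Lambda_p'\subset p^r\mathfrak M\ \text{ in both cases},\qquad x_p^{-1}\Lambda_p\subset p^r\mathfrak M\ \text{ in case (A)}.\tag{2}$$

In case (A), the function $\chi_p(\det u)|\det u|^s$ equals $1$ on the support of $\phi_p$. For suitable algebraic vectors, the local integral for $\Pi\otimes\chi$ is therefore a nonzero algebraic constant, independent of $s$ and $\chi$.

In case (B), $\phi_p$ is a constant times the Fourier transform of $\mathbf 1_{1+p^r\mathfrak M}$. Take algebraic vectors fixed by this group, with nonzero pairing. By the local functional equation [GJ, Thm. 3.3], the local integral is
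$$\prod_{v\mid p}\gamma(s+s_0,\Pi_v\otimes\chi_v,\psi_v^{-1})^{-1}$$
times a nonzero algebraic constant independent of $s$ and $\chi$.

# Part II: Interpolation

## 4. Sections of the Poincaré bundle near torsion points

Return to an elementary function with data $(\Lambda,x,y)$. Put
$$\xi^0_\sigma=c_\sigma\,\sigma(y)\quad(\sigma\in\Phi),\qquad\zeta^0_\tau=\frac{c_\tau}{2\pi i}\,\tau(x)\quad(\tau\in\bar\Phi).$$
In this section, $\tau(\Lambda)$ denotes the $\mathcal O_{\mathbb C_p}$-span of the image of a lattice under $\tau$. For $r_0\ge0$, consider the closed polydisc
$$D^*=\prod_{\sigma\in\Phi}\big(\xi^0_\sigma+p^{-r_0}c_\sigma\,\sigma(\Lambda')\big)\times\prod_{\tau\in\bar\Phi}\Big(\zeta^0_\tau+p^{-r_0}\frac{c_\tau}{2\pi i}\,\tau(\Lambda)\Big).$$
It depends only on the cosets $x+\Lambda_p$ and $y+\Lambda'_p$, so it is $\Delta$-stable. The point of the next result is that $r_0$ is independent of $x$ and $y$.

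**Proposition 4.1.1.** *There is an integer $r_0=r_0(F,\Phi,n,p)\geq 0$ with the following property. For every elementary function, there is a $\Delta$-stable affinoid neighborhood $D\subset U^{\mathrm{rig}}$ of the origin such that, for all $f\in\mathcal P(D)$, the functional $\mu_f$ extends continuously to the Tate algebra $\mathcal O(D^*)$.*

*Proof. Step 1: the polydisc.* Let
$$D=\prod_{\sigma\in\Phi}p^{r_1}\sigma(\Lambda)\times\prod_{\tau\in\bar\Phi}p^{r_1}\tau(\Lambda').$$
For large $r_1$, the $p$-adic exponential identifies $D$ with an open subgroup of the residue disc of the origin in $A\times A'$. By Lemma 2.3.1, we may also assume that $D$ avoids the divisor of $f_0$, and that the Taylor series of $f_0$ converges on $D$.

These conditions involve only the isomorphism class of the $\mathcal O$-module $\Lambda$. There are finitely many such classes, so one $r_1$ works for all $\Lambda$.

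Both factors of $D$ are torsion-free groups. The points $-x^+$ and $-y^-$ are nonzero torsion points. Hence $D\subset U^{\mathrm{rig}}$.

*Step 2: the exponential factor.* We claim that the Taylor series of every $f\in\mathcal P(D)$ has the form
$$f=\exp(-\langle\xi^0,z\rangle)\,e(\langle\zeta^0,w\rangle)\,f_1,\qquad f_1\in\mathcal O(D).\tag{3}$$
After dividing by $f_0$, it suffices to prove this for sections of $\mathcal T$.

Choose an integer $j>0$ such that $\mathrm{tr}(jy\Lambda)$ and $\mathrm{tr}(jx\Lambda')$ lie in $\mathcal O$. Put $A_1=V/j\Lambda^+$ and $A_1'=V'/j\Lambda'^-$. Let $\mathcal G$ be the rigid generic fiber of the $p$-divisible group of $A_1\times A_1'$. It is the union of the translates of the residue disc of the origin by $p$-power torsion points.

The map $z\mapsto(\mathrm{tr}\,\sigma(y)z_\sigma)_\sigma$ is a homomorphism $A_1\to B$. Composing it with $\varepsilon$ gives a rigid analytic character $\varepsilon_y$ of $\mathcal G$. On the second factor, $x$ gives a character $\varepsilon_x$ in the same way. A formal character is the exponential of its differential. So, by Section 1.4.4,
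$$\varepsilon_y^{-1}\varepsilon_x=\exp(-\langle\xi^0,z\rangle)\,e(\langle\zeta^0,w\rangle)$$
as a formal series at the origin.

Let $\tilde D\subset\mathcal G$ be the inverse image of $D$. It is a finite étale Galois cover of $D$, whose group is the $p$-primary part of $\Lambda/j\Lambda\times\Lambda'/j\Lambda'$. An element $(l,l')$ of this group multiplies $\varepsilon_y^{-1}\varepsilon_x$ by
$$\psi(\mathrm{tr}\,xl'-\mathrm{tr}\,ly)=e(\langle x,l'\rangle-\langle l,y\rangle).$$
A section of $\mathcal T$ over $D$ gives a function on $\tilde D$ with the same transformation rule. Its quotient by the unit $\varepsilon_y^{-1}\varepsilon_x$ therefore descends to $D$. This proves (3).

*Step 3: the bound.* By (3),
$$\mu_f(P)=\mu_{f_1}\big(P(\xi^0+\xi,\zeta^0+\zeta)\big).$$
Choose linear coordinates $T$ in which $D$ is the unit polydisc. Let $T^*$ be the dual coordinates for the pairing $-\langle\xi,z\rangle+2\pi i\langle\zeta,w\rangle$. If $f_1=\sum a_JT^J$, then $\mu_{f_1}(T^{*J})=J!\,a_J$, and these numbers are bounded.

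So $\mu_f$ is continuous for the supremum norm on the unit $T^*$-polydisc centered at $(\xi^0,\zeta^0)$. That polydisc is
$$\prod_\sigma\big(\xi^0_\sigma+p^{-r_1}\sigma(\mathfrak d\Lambda')\big)\times\prod_\tau\big(\zeta^0_\tau+(2\pi i)^{-1}p^{-r_1}\tau(\mathfrak d\Lambda)\big).$$
It is contained in $D^*$ as soon as $|p^{r_0-r_1}|_p\le|c_\tau|_p$ for all embeddings $\tau$. ∎

## 5. Construction of the $p$-adic $L$-functions

### 5.1. Statement of the main theorem

Superscripts on $L$ indicate omitted Euler factors. Archimedean factors are always omitted.

**Main Theorem 5.1.1.** *Let $F$ be a totally imaginary field, $\Phi$ a CM type induced from a CM subfield, and $p$ any prime. Let $\Pi$ be a cuspidal representation of $\mathrm{GL}_n$ over $F$ of weight $\lambda$, with $n\ge1$. Let $m\ge2$, and let $r_0$ be as in Proposition 4.1.1.*

**(A)** *Suppose $\Pi_p$ is $(m+r_0)$-deep with parameter $y$. There is a rigid analytic function $\mathcal L_p$ on $\mathcal W_m$ with the following property. For every Hecke character $\chi$ of conductor dividing $p^m$ and of type $k$, with $\lambda+k$ $\Phi$-critical,*
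$$\Omega_p(k,y)\,\mathcal L_p(\hat\chi)=\frac{\Gamma_{\lambda+k}(0)\,L^{(p)}(s_0,\Pi\otimes\chi)}{\Omega(\lambda+k)}.$$

**(B)** *Let $\Pi_p$ be arbitrary, and suppose $\lambda_{\tau,1}\le0$ for all $\tau\in\bar\Phi$. Fix a prime $\mathfrak q\nmid p$ of $F$. There is a rigid analytic function $\mathcal L_p^\Phi$ on $\mathcal W_m^\Phi$ such that, for every $\chi$ as above whose type is supported on $\Phi$,*
$$\Omega_p(k,1)\,\mathcal L^\Phi_p(\hat\chi)=\frac{\Gamma_{\lambda+k}(0)}{\Omega(\lambda+k)}\cdot\left.\frac{L^{(p\mathfrak q)}(s,\Pi\otimes\chi)}{\prod_{v\mid p}\gamma(s,\Pi_v\otimes\chi_v,\psi_v^{-1})}\right|_{s=s_0}.$$

*In both cases the right side is an algebraic number.*

*Proof.* Write $\mathcal W$ for $\mathcal W_m$ in case (A) and for $\mathcal W_m^\Phi$ in case (B).

*The test data.* Use the data of Sections 3.2 and 3.3. In case (A), take $r=m+r_0$. In case (B), take $r\ge m+r_0$ large enough for $\Pi_p$. In case (B) we also replace $\phi_{\mathfrak q}$ by the characteristic function of a small compact open subgroup of $G(F_{\mathfrak q})$, with fixed vectors for which the local integral is $1$.

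Write the Schwartz functions away from $p$ as combinations of characteristic functions of cosets of an $\mathcal O$-lattice. Each resulting $\phi$ restricts to an elementary function on $M$. Indeed, $y\notin\Lambda'$ follows from (2). The condition $x\notin\Lambda$ follows from (2) in case (A), and from $\phi_{\mathfrak q}(0)=0$ in case (B).

We thus have a finite $\overline{\mathbb Q}$-linear combination of triples $(\phi,\alpha,\beta)$, independent of $\chi$. Choose one neat $K=K^pK_p$ suitable for all of them, with $K_p\subset1+p^m\mathfrak M$.

*The analytic moment.* Fix a triple and a pair $(g_1,g_2)$, and put $\Delta=\Delta_{g_1}\times\Delta_{g_2}$. Since $g_{1,p}=g_{2,p}=1$, the $p$-components of the data of $\varphi_{g_1,g_2}$ are those of Section 3.3. We may therefore center $D^*$ at
$$\xi^0_\sigma=c_\sigma\sigma(y_p),\qquad\zeta^0_\tau=c_\tau\tau(x_p)/2\pi i.$$

By (2), the matrices $(\xi^0_\sigma)^{-1}\xi_\sigma$ are congruent to $1$ modulo $p^m$ on $D^*$. In case (A), the same holds for $(\zeta^0_\tau)^{-1}\zeta_\tau$. Hence
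$$\mathcal Q=Q_\lambda(\xi,\zeta)\prod_{\sigma\in\Phi}\det\big((\xi^0_\sigma)^{-1}\xi_\sigma\big)^{\kappa_\sigma}\prod_{\tau\in\bar\Phi}\det\big((\zeta^0_\tau)^{-1}\zeta_\tau\big)^{-\kappa_\tau}$$
is rigid analytic on $D^*\times\mathcal W$. In case (B) the last product is omitted, and $Q_\lambda$ is polynomial in $\zeta$ by hypothesis.

Under $(\gamma_1,\gamma_2)\in\Delta$, the two products together are multiplied by $\prod_\tau\tau(u)^{\kappa_\tau}$, where $u=\det\gamma_2/\det\gamma_1$. This $u$ is a global unit congruent to $1$ modulo $p^m$. Its image in $\mathcal O_p^\times$ is trivial in $\mathrm{Cl}_F(p^\infty)$, so the multiplier is $1$.

By Proposition 4.1.1, the rule $f\,dz\mapsto\mu_f(\mathcal Q)$ therefore defines a $\Delta$-equivariant map
$$\mathcal P(D)\otimes\omega\longrightarrow\mathcal O(\mathcal W)\otimes\mathrm{End}(W_\lambda).$$
Since $D$ is affinoid, the restriction of $E$ to $D$ lies in $H^{N-1}(\Delta,\mathcal P(D)\otimes\omega)$. Let $\mathcal E_{g_1,g_2}$ be its image under this map.

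The class $\alpha\wedge\beta$ has compact support. It is thus Poincaré dual to a class $[\alpha,\beta]\in H_{N-1}(\Delta,\mathrm{End}(W_\lambda)^\vee)$. Define
$$\mathcal F(\hat\chi)=\sum_{g_1,g_2}\hat\chi\big(\det(g_1^{-1}g_2)\big)\,\big\langle\mathcal E_{g_1,g_2},[\alpha,\beta]\big\rangle(\hat\chi),$$
and sum over the triples with their coefficients. This is a finite sum of elements of $\mathcal O(\mathcal W)$.

*Specialization.* Let $\chi$ be as in the theorem. At $\hat\chi$ we have $\mathcal Q=Q_{\lambda+k}/b(k)$, where
$$b(k)=\prod_{\sigma\in\Phi}\big(c_\sigma^n\,\sigma(\det y_p)\big)^{k_\sigma}\prod_{\tau\in\bar\Phi}\Big(\frac{2\pi i}{c_\tau}\Big)^{nk_\tau}=\Omega_p(k,y_p)\,\frac{\Omega(\lambda+k)}{\Omega(\lambda)} .$$
This specialization is a polynomial, so its moment depends only on a finite jet at the origin. Restriction to such jets factors through $D$. Hence $\mathcal E_{g_1,g_2}$ specializes to $E_{\lambda+k}(\varphi_{g_1,g_2})/b(k)$.

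The forms $\alpha_\chi=\chi_f(\det g)^{-1}\alpha$ and $\beta_\chi=\chi_f(\det g)\beta$ have level $K$. They have coefficients in $W_{\lambda+k}$ and its dual, and they belong to $(\Pi\otimes\chi)_f^\vee$ and $(\Pi\otimes\chi)_f$. Also $\hat\chi(\det g_i)=\chi_f(\det g_i)$. So Proposition 3.2.1, applied to $\Pi\otimes\chi$, gives
$$b(k)\,\mathcal F(\hat\chi)=C\,(2\pi i)^{dn(n-1)/2}\,\Gamma_{\lambda+k}(0)\sum Z(0,\phi,\alpha_\chi,\beta_\chi).$$

By Sections 3.2 and 3.3, the last sum is a fixed $C_p\in\overline{\mathbb Q}^\times$ times $L^{(p)}(s_0,\Pi\otimes\chi)$ in case (A). In case (B) it is $C_p$ times the quotient by $\gamma$-factors in the statement. Dividing $\mathcal F$ by $CC_p(2\pi i)^{dn(n-1)/2}\Omega(\lambda)$ gives the required function.

Finally, $\alpha_\chi$ and $\beta_\chi$ are defined over $\overline{\mathbb Q}$. Algebraicity now follows from Corollary 2.3.2. ∎

### 5.2. Comments on the main theorem

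**Remark 5.2.1 (Nonvanishing).** Neither function is identically zero. If $k$ is a large multiple of $\sum_{\sigma\in\Phi}\sigma$ plus a suitable fixed type, then the interpolated Euler product converges absolutely, and the $\gamma$-factors are finite and nonzero.

**Remark 5.2.2 (Uniqueness).** The formulas determine the functions on the Zariski closure of the interpolation points. If $F$ is imaginary quadratic, this closure is the whole space. The functions in (B) then glue as $m\to\infty$.

Part (A) also describes the $p$-adic size of the critical values along a ray of infinity types. When $s_0$ is the center for $\Pi$ and $\chi$ is unitary, the values below are all central.

**Corollary 5.2.3.** *In case (A), let $\chi$ have conductor dividing $p^m$ and type $k$, with $k_\sigma>0>k_\tau$ for $\sigma\in\Phi$ and $\tau\in\bar\Phi$. For large $t$, let $a_t$ be the right side of (A) for $\chi^t$. There is an integer $T\geq 1$ such that, in each residue class modulo $T$, one of the following holds.*

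1. *$a_t=0$ for all large $t$.*
2. *$a_t=0$ for only finitely many $t$, and there is a finite set $S\subset\mathbb Z_p$ such that*
$$\mathrm{ord}_p\,a_t=t\cdot\mathrm{ord}_p\,\Omega_p(k,y)+O(1)$$
*for $t$ outside any fixed neighborhood of $S$.*

*Proof.* Choose $T$ so that $\hat\chi^T$ takes values in $1+p^2\mathcal O_{\mathbb C_p}$. For each $t_0$, the map $u\mapsto\hat\chi^{t_0+Tu}$ is a rigid morphism from the closed unit disc to $\mathcal W_m$. The pullback of $\mathcal L_p$ is either zero or has finitely many zeros. In the second case, its valuation is bounded on $\mathbb Z_p$ outside any neighborhood of those zeros. It remains to note that $a_t=\Omega_p(k,y)^t\mathcal L_p(\hat\chi^t)$. ∎

## References

[AI] F. Andreatta and A. Iovita, *Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field*, arXiv:1905.00792.

[BCG] N. Bergeron, P. Charollois and L. E. García, *Eisenstein cohomology classes for $\mathrm{GL}_N$ over imaginary quadratic fields*, J. Reine Angew. Math. **797** (2023), 1–40.

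[BK] K. Bannai and S. Kobayashi, *Algebraic theta functions and the $p$-adic interpolation of Eisenstein–Kronecker numbers*, Duke Math. J. **153** (2010), 229–295.

[Bo] A. Borel, *Stable real cohomology of arithmetic groups II*, in Manifolds and Lie Groups, Birkhäuser, 1981.

[BuK] C. Bushnell and P. Kutzko, *The admissible dual of $\mathrm{GL}(N)$ via compact open subgroups*, Ann. of Math. Studies 129, 1993.

[Cl] L. Clozel, *Motifs et formes automorphes: applications du principe de fonctorialité*, in Automorphic Forms, Shimura Varieties, and $L$-functions I, Academic Press, 1990.

[EHLS] E. Eischen, M. Harris, J.-S. Li and C. Skinner, *$p$-adic $L$-functions for unitary groups*, Forum Math. Pi **8** (2020), e9.

[FK] J. Faraut and A. Korányi, *Analysis on symmetric cones*, Oxford Univ. Press, 1994.

[GH] P. Griffiths and J. Harris, *Principles of algebraic geometry*, Wiley, 1978.

[GJ] R. Godement and H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260, 1972.

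[Ka] N. Katz, *$p$-adic $L$-functions for CM fields*, Invent. Math. **49** (1978), 199–297.

[Kr] D. Kriz, *A new $p$-adic Maass–Shimura operator and supersingular Rankin–Selberg $p$-adic $L$-functions*, arXiv:1805.03605.

[KS1] G. Kings and J. Sprang, *Eisenstein–Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation*, Ann. of Math. **202** (2025).

[KS2] G. Kings and J. Sprang, *$p$-adic $L$-functions for Hecke characters of totally imaginary fields*, arXiv:2603.15446.

[Li] D. Liu, *Eisenstein–Kronecker classes and $p$-adic Rankin–Selberg $L$-functions*, arXiv:2612.50575.

[Mu] D. Mumford, *Abelian varieties*, Oxford Univ. Press, 1970.

[ST] P. Schneider and J. Teitelbaum, *$p$-adic Fourier theory*, Doc. Math. **6** (2001), 447–481.

[Ta] J. Tate, *$p$-divisible groups*, in Proceedings of a Conference on Local Fields, Springer, 1967.
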